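\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\IIo}{\mathring{\mathrm{II}}}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Ricci pinched three-manifolds and spheres of least area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Hamilton's pinching conjecture: a complete
non-compact three-manifold with non-negatively pinched Ricci curvature is
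flat. The proof uses no geometric flow and makes no assumption on volume
growth, topology or the size of the curvature. It consists of minimising one
functional over maps from the two-sphere and applying the Gauss--Bonnet
theorem.
\end{abstract}

\maketitle

\section{Introduction}

A small geodesic ball centred at a point of positive scalar curvature has
less boundary area than a Euclidean ball of the same volume. In this paper we
show that in three dimensions such a deficit, however small, cannot occur in
a complete non-compact manifold whose Ricci curvature is bounded below by a
positive multiple of its scalar curvature $\cR\geq 0$. This gives a new proof
of the following result, conjectured by Hamilton
\cite[Conjecture 3.39]{CLN}.

\begin{thm}[Hamilton's pinching conjecture]\label{main}
Let $(M^3,g_0)$ be a complete connected Riemannian three-manifold, and assume
that $\Ric\geq\e\cR\geq0$ for a constant $\e>0$. If $M$ is not compact, then
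$g_0$ is flat.
\end{thm}

Chen and Zhu \cite{CZ} treated the case of bounded, non-negative sectional
curvature. The full statement was first reached by combining three results
about a hypothetical non-flat example:
\begin{enumerate}
\item it can be evolved by a Ricci flow that stays pinched and has bounded
curvature at positive times (Lee--Topping \cite{LT});
\item once its curvature is bounded, it has cubic volume growth
(Lott \cite{Lott});
\item cubic volume growth leads to a contradiction
(Deruelle--Schulze--Simon \cite{DSS}).
\end{enumerate}
Huisken and Koerber \cite{HK} found a proof of (3) by inverse mean curvature
flow, and potential-theoretic proofs followed \cite{BMOP,BLOP,CXZ}. Each of
these needs a lower bound on the volume growth. More recently,
Deruelle--Lee--Schulze--Simon--Topping \cite{DLSST} extended the theorem to
PIC1 pinched manifolds of any dimension, replacing (2) by an argument that
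lifts the flow from (1) to local covers. To our knowledge, every proof of the
full Theorem \ref{main} so far has required both the construction of a Ricci
flow from unbounded curvature and an analysis of its possible collapse.

We replace all three steps by a direct proof of the following inequality.

\begin{thm}\label{iso}
Let $(M^3,g_0)$ be complete, connected, non-compact and oriented, with
$\Ric\geq\e\cR\geq0$ for a constant $\e>0$. Then every smoothly embedded
closed three-ball $\Omega\subset M$ satisfies
\[
\Area(\p\Omega)^{3/2}\geq 6\sqrt\pi\,\Vol(\Omega).
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
Passing to a double cover if necessary, we may assume that $M$ is oriented.
For a small geodesic ball $B_r$ centred at $p\in M$, the classical expansions
\cite{Gray}
\[
\Area(\p B_r)=4\pi r^2\Big(1-\frac{\cR(p)}{18}r^2+O(r^4)\Big),\qquad
\Vol(B_r)=\frac{4\pi r^3}{3}\Big(1-\frac{\cR(p)}{30}r^2+O(r^4)\Big)
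\]
give
\[
\frac{\Area(\p B_r)^{3/2}}{6\sqrt\pi\,\Vol(B_r)}
=1-\frac{\cR(p)}{20}r^2+O(r^4).
\]
Theorem \ref{iso} therefore forces $\cR(p)\leq0$ for every $p$. Since
$\Ric\geq0$, we obtain $\Ric\equiv0$, and in three dimensions this means that
$g_0$ is flat.
\end{proof}

\begin{rem}
The existence theorem \cite[Theorem 1.2]{LT} follows as well, by taking the
static flow. Our main outside inputs are the existence of Laplacian cut-off
functions, the Jacobian estimate of Coifman--Lions--Meyer--Semmes, and the
regularity theory for surfaces of prescribed mean curvature. Each is stated
where it is used, and none of them involves pinching.
\end{rem}

\section{Strategy of the proof}

This section is motivation only. Let $I(v)$ be the least area of a \emph{map}
$S^2\to M$ that encloses volume $v$, counted with multiplicity. Suppose for
the moment that $I$ is smooth and is attained by an immersion $\Sigma$, with
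unit normal $\nu$, second fundamental form $\II$ and mean curvature $H=I'$.
Moving $\Sigma$ at unit speed bounds $I''$ from above, and the pinching
condition combines with the Gauss--Bonnet theorem to give
\begin{equation}\label{heur}
-I^2I''\;\geq\;\int_\Sigma\big(|\II|^2+\Ric(\nu,\nu)\big)
\;\geq\;8\pi\e+\frac{1-\e}{2}\int_\Sigma H^2 .
\end{equation}
For $y=I^{3/2}$ this reads $yy''\leq\frac\e3\big((y')^2-36\pi\big)$. If the
slope of $y$ ever drops below its Euclidean value $6\sqrt\pi$, then $y$ must
return to zero at a finite volume. But a sphere cannot enclose a positive
volume with no area.

The second inequality in \eqref{heur} is essentially the genus zero estimate
of Huisken and Koerber \cite{HK}. The first is the method of Bavard--Pansu
\cite{BP} and Bray \cite{Bray} for the usual isoperimetric profile, and
Bray's work also combines it with Gauss--Bonnet. The new point is to apply
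these ideas to maps of $S^2$. Boundaries of sets and level sets of functions
may be tori, for which the term $8\pi\e$ is lost. A map keeps its genus, and
because it may overlap itself, collapsing of $M$ does not obstruct it.

Two things are needed to turn this into a proof. In Section \ref{apriori} we
replace $M$ by a closed manifold in which the second inequality of
\eqref{heur} holds up to a small error. The conformal change used for this
is in the spirit of the one, due to Hochard, that localises the flow in
\cite{LT}. In Section \ref{existence} we produce the sphere, by minimising
$(\text{energy})^{3/2}-Y(\text{volume})$ for an explicit function $Y$. A
minimising sequence may break into several bubbles, but any one of them will
serve. Minimising the energy of a map under a volume constraint goes back to
Wente \cite{Wente}, and our compactness argument follows the pattern of
Brezis--Coron \cite{BC} and Lions \cite{Lions}. For a min-max construction of
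constant mean curvature spheres, see Cheng--Zhou \cite{ChZh}.

\section{A priori estimates for spheres}\label{apriori}

Let $(N^3,g)$ be a closed oriented Riemannian manifold. A \emph{branched
sphere} is a smooth, weakly conformal map $u:S^2\to N$ whose differential
vanishes at only finitely many points. We write $\Sigma$ for the complement
of these points, equipped with the metric $u^*g$, and $\int_\Sigma$ for
integration against its area measure. Functions on $N$ are pulled back to
$\Sigma$ without comment. The unit normal $\nu$ points in the direction of
$u_x\times u_y$ in oriented coordinates, $H=\operatorname{div}_\Sigma\nu$ is
the mean curvature, $\IIo$ is the trace-free part of $\II$, and $K$ is the
Gauss curvature. We set
\[
q:=|\II|^2+\Ric(\nu,\nu)=|\IIo|^2+\tfrac12H^2+\Ric(\nu,\nu).
\]
The Gauss equation reads
\begin{equation}\label{gauss}
K=\tfrac12\cR-\Ric(\nu,\nu)+\tfrac14H^2-\tfrac12|\IIo|^2 .
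\end{equation}
We first recall that branch points only help in the Gauss--Bonnet theorem.

\begin{lma}\label{GB}
A branched sphere with $\int_\Sigma|\II|^2<\infty$ satisfies
$\int_\Sigma K\geq4\pi$.
\end{lma}

\begin{proof}
By \eqref{gauss}, $K$ is integrable. Write $u^*g=e^{2f}g_{S^2}$, so that
$Ke^{2f}=1-\Delta_{S^2}f$ on $\Sigma$, and $f\to-\infty$ at the branch
points. If $L$ is a regular value of $f$, then the divergence theorem shows
that $\Delta_{S^2}f$ has non-positive integral over $\{f>L\}$ with respect to
the round metric. Hence the total curvature of $\{f>L\}$ is at least its round
area. Now let $L\to-\infty$ through regular values.
\end{proof}

The next lemma is the only place where we use the hypotheses on $M$.

\begin{lma}\label{closing}
Let $(M,g_0)$ be as in Theorem \ref{iso}, with $\e\leq\frac12$. Let
$\Omega\subset M$ be a compact smooth domain and let $\delta\in(0,1)$. Then
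there exist a closed oriented manifold $(N^3,g)$ containing an isometric copy
of $\Omega$, and a smooth two-form $\omega$ on $N$, such that
\begin{enumerate}
\item[(a)] $d\omega=h\,d\mathrm{vol}_g$, where $|h|\leq1$,
$|\nabla h|\leq2\delta$, and $h\equiv1$ on $\Omega$;
\item[(b)] every branched sphere in $N$ with $\int_\Sigma|\II|^2<\infty$
satisfies
\[
\int_\Sigma q\;\geq\;8\pi\e+\frac{1-\e}2\int_\Sigma H^2
-8\delta\int_\Sigma(1+|H|).
\]
\end{enumerate}
\end{lma}

\begin{proof}
On a complete manifold with $\Ric\geq0$, for any compact set and any
$\delta>0$, there is a smooth compactly supported function $\chi$ with values
in $[0,1]$ that equals $1$ on the compact set and satisfies
\[
|\nabla\chi|\leq\delta,\qquad|\Delta\chi|\leq\delta;
\]
see \cite[Theorem 2.2]{Gun}, or \cite[Theorem 6.33]{CC}. Take such a function
with $\chi\equiv1$ near $\Omega$. Choose a compact connected smooth domain in
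$M$ whose interior contains $\supp\chi$. Since $M$ is non-compact, this domain
has non-empty boundary. Let $N$ be its double. We regard $\chi$ as a function
on $N$ supported in the first copy, and fix a metric $g_1$ on $N$ that agrees
with $g_0$ near $\supp\chi$. For a small $\tau\in(0,1)$, to be chosen, put
\[
\eta:=\tau+(1-\tau)\chi,\qquad g:=\eta^{-2}g_1 .
\]
Then $g=g_0$ near $\Omega$. A subscript $1$ will refer to $g_1$.

To prove (a), let $c$ be the mean value of $\chi$ on $(N,g)$. Since
$\chi\leq\eta$ and $\tau\leq\eta$, with $\eta=\tau$ off $\supp\chi$,
\[
0\leq c=\frac{\int_N\chi\eta^{-3}\,d\mathrm{vol}_1}
{\int_N\eta^{-3}\,d\mathrm{vol}_1}
\leq\frac{\tau^{-2}\Vol_1(N)}{\tau^{-3}\Vol_1(N\setminus\supp\chi)} .
\]
Thus $c\leq\frac12$ for small $\tau$. The function $h:=(\chi-c)/(1-c)$ then
has the stated bounds, because $|\nabla\chi|_g=\eta|\nabla\chi|_1\leq\delta$.
It has mean zero and $N$ is connected, so $h\,d\mathrm{vol}_g$ is exact.

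To prove (b), consider on $\Sigma$ the function
\[
P:=q-2\e K-\tfrac{1-\e}{2}H^2 .
\]
Using \eqref{gauss} to eliminate either $K$ or $\Ric(\nu,\nu)$, we find
\begin{align}
P&=(1+2\e)\Ric(\nu,\nu)-\e\cR+(1+\e)|\IIo|^2\label{Pone}\\
&=\tfrac12\cR+\tfrac12|\IIo|^2+(1+2\e)\big(\tfrac14H^2-K\big).\label{Ptwo}
\end{align}
The same formulae hold for the function $P_1$ defined using $g_1$. By
\eqref{Pone} and the pinching condition, $P_1\geq0$ at points that are mapped
into $\supp\chi$. Elsewhere $\eta=\tau$ and $P_1\geq-C$, where $C$ depends
only on $(N,g_1)$. After reducing $\tau$, we therefore have
$\eta^2P_1\geq-\delta$ on every branched sphere.

Write $\eta'=d\eta(\nu_1)$. The standard formulae for a conformal change are
\begin{gather*}
\cR=\eta^2\cR_1+4\eta\Delta_1\eta-6|\nabla\eta|_1^2,\qquad
|\IIo|^2=\eta^2|\IIo_1|_1^2,\\
\eta H_1=H+2\eta',\qquad K=\eta^2K_1+\Delta_\Sigma\log\eta .
\end{gather*}
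Substituting them into \eqref{Ptwo}, and recalling that $\eta\leq1$,
$\delta<1$ and $1+2\e\leq2$, we obtain
\begin{align*}
P&=\eta^2P_1+2\eta\Delta_1\eta-3|\nabla\eta|_1^2
-(1+2\e)\big(H\eta'+(\eta')^2+\Delta_\Sigma\log\eta\big)\\
&\geq-8\delta-2\delta|H|-(1+2\e)\Delta_\Sigma\log\eta .
\end{align*}
Because $u$ is conformal and $\log\eta\circ u$ is smooth on all of $S^2$,
\[
\int_\Sigma\Delta_\Sigma\log\eta=\int_{S^2}\Delta_{S^2}(\log\eta\circ u)=0 .
\]
Hence $\int_\Sigma P\geq-8\delta\int_\Sigma(1+|H|)$, and (b) follows from
Lemma \ref{GB}.
\end{proof}

\section{Lemmas on maps from the two-sphere}\label{lemmas}

Here we collect some known facts. Let $(N^3,g)$ be closed and oriented, and
let $\omega$ be a smooth two-form on $N$ with $d\omega=h\,d\mathrm{vol}_g$.
Embed $N$ isometrically in some $\RR^d$, and let $\Pi$ be the nearest point
projection onto $N$ from a tubular neighbourhood. For
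$u\in\cW:=W^{1,2}(S^2,N)$, set
\[
E(u)=\frac12\int_{S^2}|du|^2,\qquad
\Area(u)=\int_{S^2}|u_x\wedge u_y|\,dx\,dy,\qquad
V(u)=\int_{S^2}u^*\omega .
\]
These functionals, and their restrictions to subsets of $S^2$, are continuous
under strong $W^{1,2}$ convergence. They are invariant under
orientation-preserving conformal changes of variable. We have $\Area\leq E$,
with equality for weakly conformal maps. For $\psi\in C^\infty(S^2,\RR^d)$ of
small supremum norm, we write
\[
u^\psi:=\Pi(u+\psi)\in\cW .
\]
We will twice use the logarithmic cut-off: for each finite set $Z\subset S^2$
there exist $\phi_j\in C_c^\infty(S^2\setminus Z)$ with
\begin{equation}\label{logcut}
0\leq\phi_j\leq1,\qquad\phi_j\to1\ \text{pointwise on }S^2\setminus Z,\qquad
\int_{S^2}|\nabla\phi_j|^2\to0 .
\end{equation}

The first lemma is Morrey's device for passing between area and energy.

\begin{lma}\label{morrey}
For each $u\in\cW$ there exist $w_j\in\cW$ with $E(w_j)\to\Area(u)$ and
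$V(w_j)\to V(u)$.
\end{lma}

\begin{proof}
Smooth maps are dense in $\cW$ \cite[Section 4]{SU}, so we may assume that $u$
is smooth. By uniformisation, there is an orientation-preserving conformal
diffeomorphism $f_j$ from the round sphere to $(S^2,u^*g+j^{-1}g_{S^2})$. Then
$w_j:=u\circ f_j$ satisfies $V(w_j)=V(u)$ and
\[
\Area(u)\leq E(w_j)\leq\Area(S^2,u^*g+j^{-1}g_{S^2})\to\Area(u).\qedhere
\]
\end{proof}

Identify $S^2$ with $\RR^2\cup\{\infty\}$. Let $[u]_{\BMO}$ be the supremum,
over all discs $D\subset\RR^2$, of the mean oscillation
$|D|^{-1}\int_D|u-u_D|$, where $u_D$ is the mean of $u$ on $D$.

\begin{lma}\label{jac}
There exist $C_1$ and $C_2$, depending only on $N\subset\RR^d$ and $\omega$,
such that all $u\in\cW$ satisfy
\[
|V(u)|\leq C_1[u]_{\BMO}\,E(u)\leq C_2E(u)^{3/2}.
\]
\end{lma}

\begin{proof}
The theorem of Coifman--Lions--Meyer--Semmes \cite[Theorem II.1]{CLMS},
together with the duality between the Hardy space and $\BMO$ \cite{FS}, states
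that
\[
\Big|\int_{\RR^2}b\,df_1\wedge df_2\Big|
\leq C[b]_{\BMO}\|df_1\|_{L^2}\|df_2\|_{L^2}
\]
whenever $b$ is bounded and $df_1,df_2\in L^2(\RR^2)$. Extend $\omega$ to a
smooth compactly supported form $\sum\omega_{ij}\,dy^i\wedge dy^j$ on $\RR^d$,
and take $b=\omega_{ij}\circ u$, $f_1=u^i$ and $f_2=u^j$. Since $\omega_{ij}$
is Lipschitz, $[b]_{\BMO}\leq C[u]_{\BMO}$, which gives the first inequality.
The second is the Poincar\'e inequality on discs.
\end{proof}

\begin{lma}\label{reg}
Let $\lambda\in\RR$, let $Z\subset S^2$ be finite, and let $u\in\cW$ be
non-constant. Suppose that
$\frac{d}{dt}\big|_{t=0}(E-\lambda V)(u^{t\psi})=0$ for all
$\psi\in C_c^\infty(S^2\setminus Z,\RR^d)$. Then $u$ is a branched sphere with
$H=\lambda h$.
\end{lma}

\begin{proof}
The derivative is the integral of an expression that is linear in
$(\psi,d\psi)$ and bounded by $C(|du||d\psi|+|du|^2|\psi|)$. Testing with
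$\phi_j\psi$, for $\phi_j$ as in \eqref{logcut}, shows that it vanishes for
all $\psi\in C^\infty(S^2,\RR^d)$. Rivi\`ere's theorem \cite[Theorem I.2]{Riv}
states that, for any smooth two-form $\beta$ on $N$, every $W^{1,2}$ critical
point of $E(u)+\int u^*\beta$ on a two-dimensional disc is continuous. So $u$
is a continuous weak solution of the Euler--Lagrange equation, which in
conformal coordinates is
\begin{equation}\label{EL}
\nabla_xu_x+\nabla_yu_y=-\lambda h(u)\,u_x\times u_y .
\end{equation}
Viewed in $\RR^d$, this says that $\Delta u$ is quadratic in $du$, with
coefficients depending smoothly on $u$. Continuous $W^{1,2}$ solutions of such
systems are smooth \cite[Chapter 8]{LU}.

The right-hand side of \eqref{EL} is orthogonal to $u_x$ and $u_y$, so the
Hopf differential of $u$ is holomorphic. On $S^2$ it must vanish, so $u$ is
weakly conformal. By Hartman--Wintner \cite{HW}, the differential of a
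non-constant smooth solution of $|\Delta u|\leq C|du|$ on a connected surface
has isolated zeros. Away from these, \eqref{EL} says that $H=\lambda h$.
\end{proof}

\section{Existence of a stable sphere}\label{existence}

We keep the setting of Section \ref{lemmas}. The following proposition makes
no assumption on curvature.

\begin{prop}\label{sphere}
Let $Y:\RR\to[0,\infty)$ be a Lipschitz function that is smooth on an interval
$(0,T)$ and vanishes outside it. Suppose that $E(u_0)^{3/2}<Y(V(u_0))$ for
some $u_0\in\cW$. Then there exist $v\in(0,T)$, a number $\alpha>0$ with
$\alpha^{3/2}<Y(v)$, and a branched sphere of area at most $\alpha$, such that
\[
H=\lambda h,\quad\text{where }\lambda:=\frac{2Y'(v)}{3\sqrt\alpha},
\qquad\qquad\int_\Sigma|\II|^2<\infty,
\]
and
\begin{equation}\label{stab}
\int_\Sigma\big(q+\lambda\,\p_\nu h\big)\leq
\Big(\frac{\lambda^2}{2\alpha}-\frac{2Y''(v)}{3\sqrt\alpha}\Big)
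\Big(\int_\Sigma h\Big)^2 .
\end{equation}
\end{prop}

\begin{proof}
Define
\[
m:=\inf_{w\in\cW}\big(E(w)^{3/2}-Y(V(w))\big).
\]
Then $-\sup Y\leq m<0$. By Lemma \ref{morrey}, whether $G$ denotes $E$ or
$\Area$, we have
\begin{equation}\label{lower}
G(w)^{3/2}\geq Y(V(w))+m\qquad\text{for all }w\in\cW .
\end{equation}
Let $u_k$ be a minimising sequence. Its energy is bounded, and hence so is
$V(u_k)$. We may therefore assume that $E(u_k)\to\alpha$ and $V(u_k)\to v$,
where
\begin{equation}\label{touch}
\alpha^{3/2}=Y(v)+m<Y(v).
\end{equation}
In particular $Y(v)>0$, so $v\in(0,T)$.

\medskip
\noindent\emph{Step 1: A non-constant weak limit.}
Since $v\neq0$, Lemma \ref{jac} gives $c>0$ such that, for large $k$, the map
$u_k$ has mean oscillation at least $c$ on some disc in $\RR^2$. After
precomposing $u_k$ with a translation and a dilation, which changes neither
$E$ nor $V$, we may take this to be the unit disc. A subsequence then
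converges weakly in $W^{1,2}(S^2)$, strongly in $L^2$ and almost everywhere to
some $u\in\cW$. The mean oscillation passes to the limit, so $u$ is
non-constant and $0<E(u)\leq\alpha$.

\medskip
\noindent\emph{Step 2: Strong convergence away from a finite set.}
Passing to a further subsequence, we may assume that the energy measures
$\frac12|du_k|^2$ converge weakly to a measure $\mu$ on $S^2$. By lower
semicontinuity, $\mu=\frac12|du|^2+\sigma$ with $\sigma\geq0$. We claim that
there is a constant $C$ such that, for every $x\in S^2$ and almost every
$r\in(0,1)$, the geodesic disc $D=D_r(x)$ satisfies
\begin{equation}\label{reverse}
\sigma(D)\leq C\mu(D)^{3/2}.
\end{equation}

For almost every $r$ we have $\mu(\p D)=0$ and, by Fatou's lemma, a
subsequence of the traces $u_k|_{\p D}$ is bounded in $W^{1,2}(\p D)$. Along
this subsequence, $(u_k-u)|_{\p D}\to0$ both uniformly and in
$W^{1/2,2}(\p D)$, by compact embedding. The harmonic extensions
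$\zeta_k:D\to\RR^d$ of these boundary values therefore tend to zero uniformly
and in $W^{1,2}(D)$. For large $k$, define $w_k\in\cW$ by
\[
w_k:=\Pi(u+\zeta_k)\ \text{ on }D,\qquad w_k:=u_k\ \text{ on }S^2\setminus D .
\]
Then $w_k\to u$ strongly in $W^{1,2}(D)$, so $E(w_k)\to\alpha-\sigma(D)$.

Now glue $u_k|_D$ to the map obtained from $w_k|_D$ by conformal reflection in
$\p D$. The result is an element of $\cW$ with volume $V(u_k)-V(w_k)$ and
energy at most $2\mu(D)+o(1)$. By Lemma \ref{jac},
\[
\limsup_{k\to\infty}|V(w_k)-v|\leq C_2\big(2\mu(D)\big)^{3/2}.
\]
Applying \eqref{lower} to $w_k$, and using \eqref{touch} and the Lipschitz
bound on $Y$, we find that
\[
\big(\alpha-\sigma(D)\big)^{3/2}\geq\alpha^{3/2}-C'\mu(D)^{3/2},
\]
with $C'$ independent of $D$. The left-hand side is at most
$\sqrt\alpha\,(\alpha-\sigma(D))$, so \eqref{reverse} follows.

Since $\sigma\leq\mu$, the differentiation theorem for Radon measures and
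\eqref{reverse} give
\[
\frac{d\sigma}{d\mu}(x)=\lim_{r\to0}\frac{\sigma(D_r(x))}{\mu(D_r(x))}
\leq C\mu(\{x\})^{1/2}\qquad\text{for $\mu$-almost every }x .
\]
Thus $\sigma$ is carried by the set $Z$ of atoms of $\mu$. At an atom,
\eqref{reverse} gives $\mu(\{x\})=\sigma(\{x\})\leq C\mu(\{x\})^{3/2}$, so
$\mu(\{x\})\geq C^{-2}$, and $Z$ is finite. No energy is lost outside $Z$, and
so $u_k\to u$ strongly in $W^{1,2}_{\mathrm{loc}}(S^2\setminus Z)$.

\medskip
\noindent\emph{Step 3: First variation.}
By \eqref{touch}, the function $J(s):=(Y(s)+m)^{2/3}$ is defined and smooth
near $s=v$, with
\begin{equation}\label{Jder}
J(v)=\alpha,\qquad J'(v)=\lambda,\qquad
J''(v)=\frac{2Y''(v)}{3\sqrt\alpha}-\frac{\lambda^2}{2\alpha}.
\end{equation}
Let $\psi\in C_c^\infty(S^2\setminus Z,\RR^d)$ be small in $C^1$, and let $G$
be either $E$ or $\Area$. The maps $u_k^\psi$ and $u_k$ differ only on
$\supp\psi$, where they converge strongly to $u^\psi$ and $u$. Since
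$G(u_k)\leq E(u_k)$, it follows that
\[
\limsup_{k\to\infty}G(u_k^\psi)\leq\alpha+G(u^\psi)-G(u),\qquad
\lim_{k\to\infty}V(u_k^\psi)=v+V(u^\psi)-V(u).
\]
Applying \eqref{lower} to $u_k^\psi$ and letting $k\to\infty$ gives
\begin{equation}\label{locmin}
G(u^\psi)-G(u)\geq J\big(v+V(u^\psi)-V(u)\big)-J(v),
\end{equation}
with equality when $\psi=0$. Take $G=E$, replace $\psi$ by $t\psi$, and
differentiate at $t=0$. This verifies the hypothesis of Lemma \ref{reg}, so
$u$ is a branched sphere with $H=\lambda h$. Its area is $E(u)\leq\alpha$.

\medskip
\noindent\emph{Step 4: Second variation.}
Enlarge $Z$ to include the branch points. For
$\phi\in C_c^\infty(S^2\setminus Z)$, consider $w_t:=\exp_u(t\phi\nu)$. At
$t=0$, the standard variation formulae are
\begin{gather*}
\frac{d}{dt}V(w_t)=\int_\Sigma h\phi,\qquad
\frac{d^2}{dt^2}V(w_t)=\int_\Sigma(hH+\p_\nu h)\phi^2,\\
\frac{d^2}{dt^2}\Area(w_t)=\int_\Sigma\big(|\nabla\phi|^2+(H^2-q)\phi^2\big).
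\end{gather*}
For small $t$ we have $w_t=u^\psi$ with $\psi=w_t-u$, so \eqref{locmin}
applies with $G=\Area$. Comparing second derivatives at $t=0$, and using
$H=\lambda h$ and $J'(v)=\lambda$, we obtain
\[
\int_\Sigma(q+\lambda\,\p_\nu h)\phi^2
\leq\int_\Sigma|\nabla\phi|^2-J''(v)\Big(\int_\Sigma h\phi\Big)^2 .
\]
Take $\phi=\phi_j$ from \eqref{logcut}. By conformal invariance,
$\int_\Sigma|\nabla\phi_j|^2\to0$. Fatou's lemma applies to the term
$|\II|^2\phi_j^2$, and dominated convergence to the others. Hence
$\int_\Sigma|\II|^2<\infty$, and \eqref{Jder} gives \eqref{stab}.
\end{proof}

It remains to choose $Y$ and to compare \eqref{stab} with Lemma
\ref{closing}.

\begin{proof}[Proof of Theorem \ref{iso}]
We may assume that $\e\leq\frac12$. Suppose that the inequality fails for
$\Omega$. We fix the following constants, in order:
\begin{itemize}
\item $a\in(0,6\sqrt\pi)$ with $\Area(\p\Omega)^{3/2}<a\Vol(\Omega)$;
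\item $\gamma:=8\pi-\frac29a^2$, which is positive;
\item $\kappa\in(0,1)$ with $2a^2\kappa\leq\e\gamma$;
\item $T>\Vol(\Omega)$, so large that the function
\[
Y(s):=as\big(1-(s/T)^\kappa\big),\qquad s\in[0,T],
\]
satisfies $\Area(\p\Omega)^{3/2}<Y(\Vol(\Omega))$.
\end{itemize}
Extend $Y$ by zero to $\RR$. On $(0,T)$ we have
$Y'=a-a(1+\kappa)(s/T)^\kappa$ and $sY''=-a\kappa(1+\kappa)(s/T)^\kappa$, so
\begin{equation}\label{Ybounds}
0<Y\leq aT,\qquad|Y'|\leq a,\qquad0\leq-YY''\leq2a^2\kappa\leq\e\gamma .
\end{equation}

Now let $\delta\in(0,1)$ be arbitrary, and take $(N,g)$, $\omega$ and $h$ from
Lemma \ref{closing}. Let $u_0:S^2\to\p\Omega\subset N$ be an
orientation-preserving conformal diffeomorphism. Then
$E(u_0)=\Area(\p\Omega)$, and $V(u_0)=\Vol(\Omega)$ by Stokes' theorem.
Proposition \ref{sphere} therefore provides $v$, $\alpha$, $\lambda$ and a
branched sphere $\Sigma$. By \eqref{Ybounds},
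\begin{equation}\label{sizes}
\alpha\leq(aT)^{2/3},\qquad
\int_\Sigma H^2\leq\lambda^2\alpha\leq\tfrac49a^2,\qquad
\int_\Sigma|H|\leq|\lambda|\alpha\leq\tfrac23a(aT)^{1/3}.
\end{equation}
We estimate the two terms on the right-hand side of \eqref{stab} using
$(\int_\Sigma h)^2\leq\alpha\int_\Sigma h^2$ and
$(\int_\Sigma h)^2\leq\alpha^2$ respectively. Since $|\nabla h|\leq2\delta$
and $\alpha^{3/2}<Y(v)$, this gives
\[
\int_\Sigma q\leq\frac12\int_\Sigma H^2+\frac23\alpha^{3/2}|Y''(v)|
+2\delta|\lambda|\alpha
\leq\frac12\int_\Sigma H^2+\frac23\e\gamma+2\delta|\lambda|\alpha .
\]
On the other hand, Lemma \ref{closing}(b) gives
\[
\int_\Sigma q\geq8\pi\e+\frac{1-\e}{2}\int_\Sigma H^2
-8\delta\alpha-8\delta|\lambda|\alpha .
\]
Combining these with \eqref{sizes}, we conclude that
\[
\frac{\e\gamma}{3}\leq\e\Big(8\pi-\frac12\int_\Sigma H^2\Big)-\frac23\e\gamma
\leq\delta\big(8\alpha+10|\lambda|\alpha\big)
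\leq\delta\big(8(aT)^{2/3}+7a(aT)^{1/3}\big).
\]
The constants $a$, $\gamma$ and $T$ were fixed before $\delta$, so this is
false for sufficiently small $\delta$.
\end{proof}

\end{document}
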